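\documentclass[10pt,a4paper,leqno]{article}
\usepackage{a4,amsmath,amssymb,amsthm,dsfont}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\1{\mathds 1}
\newcommand\alp{\boldsymbol\alpha}
\newcommand\E{\mathcal E}
\newcommand\eps{\varepsilon}
\newcommand\n{\mathfrak n}
\newcommand\hs[1]{\Vert #1\Vert_{\sigma_2}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{\bf The thermodynamic limit of the Dirac-Fock model.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known existence theorems for Dirac-Fock (DF) molecules require the total nuclear charge to be at most of order $1/\alpha$, where $\alpha$ is the fine-structure constant. They therefore say nothing about bulk matter. We prove that neutral molecules of arbitrary size have a DF ground state, provided $\alpha$ and $\alpha$ times the \emph{local} nuclear charge are below a universal constant. We then prove that the energy per unit volume of a crystal or a random alloy has a thermodynamic limit. Following S\'er\'e, we minimize over density matrices orthogonal to their own Dirac sea. We add a bound on their electrostatic potential, and we show that large systems collapse without it. The main tool is a version of S\'er\'e's projection procedure whose constants do not depend on the number of particles.
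\end{abstract}

\section{Introduction.}

A model of matter should have ground states for samples of any size, and an energy per unit volume that converges when the sample grows. In nonrelativistic quantum mechanics this has been studied in depth. The thermodynamic limit is known for the many-body problem \cite{LL,Fef,HLSo}, for Thomas-Fermi theory \cite{LS} and for models of Hartree-Fock type \cite{CLL,HLSo}. Disordered systems are treated in \cite{BL,CaLL}.\medskip

In relativistic quantum chemistry the Hartree-Fock model is replaced by the Dirac-Fock (DF) model, whose energy is unbounded from below. Solutions of the DF equations were constructed by Esteban and S\'er\'e \cite{ES1} and by Paturel \cite{P}. Ground states were obtained in perturbative regimes in \cite{ES2,HS}. S\'er\'e \cite{S} then defined the ground state as a minimizer among the density matrices that live in the positive spectral subspace of their own mean-field operator, and he proved its existence by means of an iterative procedure. This definition has been used to study the Scott correction \cite{FLT}, Mittleman's principle \cite{M1} and relativistic corrections \cite{M2}.

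To our knowledge, every existence result for finite systems assumes that $\alpha Z$ is below a constant of order one, $Z$ being the \emph{total} nuclear charge. For a given $\alpha$ this allows only a bounded number of atoms, so the thermodynamic limit has remained out of reach. Catto, Meng, Paturel and S\'er\'e \cite{CMPS} have constructed minimizers for a DF model of crystals, but periodicity is imposed there from the start, and the model is not derived from finite samples. In this paper we remove the restriction on $Z$ and we prove that the thermodynamic limit exists.\medskip

We use units in which $\hbar=m=c=1$. The free Dirac operator $D=-i\alp\cdot\nabla+\beta$ acts in $\mathcal H=L^2(\R^3,\C^4)$, has domain $H^1$ and satisfies $D^2=1-\Delta$. The nuclei are described by a positive measure $\n$ of mass $Z$, finite unless otherwise stated. Our only assumption is that, for a small constant $\eps$,
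\begin{equation}\label{H}
0<\alpha\le\eps\qquad\text{and}\qquad \alpha\,\n\big(B(x,\ell)\big)\le\eps\quad\forall x\in\R^3,\qquad\text{where }\ell:=\alpha^{-1/2}.
\end{equation}
The length $\ell$ is much smaller than the Bohr radius $\alpha^{-1}$. In ordinary matter, \eqref{H} is thus a condition on each nucleus separately. We split the nuclear potential by setting
\[
\nu(x):=\frac{\n(B(x,\ell))}{|B(0,\ell)|}\,,\qquad V:=\alpha(\n-\nu)*\frac1{|x|}\,.
\]
By Newton's theorem, $V(x)$ is nonnegative and depends only on the nuclei in $B(x,\ell)$.

Let $X$ be the space of self-adjoint operators $\gamma$ such that $|D|^{1/2}\gamma|D|^{1/2}$ is trace-class, and let
\[
\Gamma:=\{\gamma\in X:\ 0\le\gamma\le1,\ \tr\gamma\le Z\}.
\]
We write $\rho_\gamma$ for the density of $\gamma$ and $K_\gamma$ for the operator with kernel $\gamma(x,y)/|x-y|$. We put
\[
\Phi_\gamma:=\alpha(\rho_\gamma-\nu)*\frac1{|x|}\,,\qquad \Ex(\gamma):=\iint\frac{|\gamma(x,y)|^2}{|x-y|}\,dx\,dy\,.
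\]
The DF energy and the mean-field operator are
\begin{align*}
\E(\gamma)&:=\tr\big((D-1-V)\gamma\big)+\frac12\int\Phi_\gamma(\rho_\gamma-\nu)-\frac\alpha2\Ex(\gamma),\\
D_\gamma&:=D-V+\Phi_\gamma-\alpha K_\gamma\,.
\end{align*}
Traces are understood in the sense of quadratic forms. The operator $D_\gamma$ is the usual DF operator, self-adjoint on $H^1$. The functional $\E$ is the usual DF energy with the rest mass subtracted, plus the constant $\frac\alpha2\iint\nu(x)\nu(y)|x-y|^{-1}$, which accounts for the nuclear repulsion (see Remark \ref{repulsion}).

We say that $\gamma$ is a \emph{Fermi state} of a self-adjoint operator $H$ at level $\mu$ if
\[
\1_{(0,\mu)}(H)\le\gamma\le\1_{(0,\mu]}(H).
\]
Such a state commutes with $H$. The self-consistent DF equation asks that $\gamma$ be a Fermi state of $D_\gamma$.\medskip

The \emph{admissible} states of \cite{S} are the elements of
\[
\Gamma^+:=\{\gamma\in\Gamma:\ \1_{(0,\infty)}(D_\gamma)\,\gamma=\gamma\}.
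\]
When $\alpha Z$ is small, the ground state is a minimizer of $\E$ on $\Gamma^+$. This cannot be kept unchanged for large systems, because many electrons can create a potential that lifts states of negative kinetic energy above zero.

\begin{prop}\label{collapse}
There is a universal constant $C$ such that, if \eqref{H} holds with $\eps$ small enough and $Z\ge C\alpha^{-3/2}$, then $\inf_{\Gamma^+}\E=-\infty$.
\end{prop}

We therefore exclude potentials that exceed a fixed fraction $L$ of the rest energy.

\begin{definition}\label{def}
We set
\[
E(\n):=\inf\big\{\E(\gamma):\ \gamma\in\Gamma^+,\ \Vert\Phi_\gamma\Vert_{L^\infty}\le L\big\},
\]
and we call any minimizer a DF ground state for $\n$.
\end{definition}

For a large molecule it is not obvious that this set is nonempty: it does not contain $\gamma=0$. Our first main result says that minimizers exist and that the added constraint is not active.

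\begin{thm}[Ground states of arbitrary size]\label{main}
There is a universal $L>0$ with the following property. For each $\delta\in(0,L/10]$ there is $\eps>0$ such that, for all $\alpha$ and $\n$ satisfying \eqref{H} with $0<Z<\infty$:\medskip

$\bullet$ $E(\n)$ is attained, and $|E(\n)|\le11\,\delta Z$.\medskip

$\bullet$ Every ground state $\gamma$ satisfies $\tr\gamma=Z$ and $\Vert\Phi_\gamma\Vert_{L^\infty}\le5\delta$.\medskip

$\bullet$ Every ground state $\gamma$ is a Fermi state of $D_\gamma$ at some level $\mu\in(1-3\delta,1]$.
\end{thm}

Now fix a lattice in $\R^3$ and tile space by the translates of a half-open fundamental parallelepiped, called cells. A \emph{domain} is a finite nonempty union of cells. We measure its boundary by
\[
b(\Omega):=\int_\Omega\frac{dx}{1+\dist(x,\Omega^c)}\,.
\]
The condition $b(\Omega_j)/|\Omega_j|\to0$ is the usual van Hove condition. A block $Q_n$ of $n\times n\times n$ cells has $b(Q_n)=O(n^2\log n)$. A \emph{random alloy} is a measure $\n$ obtained by placing in each cell, independently and with the same law, one of finitely many given charge distributions. If there is only one of them, $\n$ is a perfect crystal.

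\begin{thm}[Thermodynamic limit]\label{thermo}
Let $L$ and $\eps$ be as in Theorem \ref{main}, and let $\n$ be a random alloy all of whose realizations satisfy \eqref{H}. There is a deterministic number $e_\infty$ such that, for every strictly increasing sequence of domains with $b(\Omega_j)/|\Omega_j|\to0$,
\[
\lim_{j\to\infty}\frac{E(\n\1_{\Omega_j})}{|\Omega_j|}=e_\infty\qquad\text{almost surely.}
\]
For a perfect crystal, $E(\n\1_{Q_n})=e_\infty|Q_n|+O(n^2\log n)$.
\end{thm}

We also obtain solutions for infinite systems with no periodicity or stationarity at all.

\begin{corollary}\label{infinite}
Let $\delta$ and $\eps$ be as in Theorem \ref{main}, and let $\n$ be any measure of infinite mass satisfying \eqref{H}. Then there are a locally trace-class operator $0\le\gamma\le1$ with $K_\gamma$ bounded, and a Lipschitz function $\Phi$ with $|\Phi|\le5\delta$, such that $-\Delta\Phi=4\pi\alpha(\rho_\gamma-\nu)$ and $\gamma$ is a Fermi state of $D-V+\Phi-\alpha K_\gamma$ at a level $\mu\in[1-3\delta,1]$.
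\end{corollary}

\begin{remark}
By Theorem \ref{main}, neither $E(\n)$ nor the ground states change if $L$ is replaced in Definition \ref{def} by any number in $[5\delta,L]$.
\end{remark}

\begin{remark}\label{repulsion}
For point nuclei of charges $z_k$, the constant included in $\E$ is at most the nuclear repulsion plus $\frac{3\alpha}{5\ell}\sum_kz_k^2$, with equality if their mutual distances are at least $2\ell$. The last sum is additive and bounded by $Z$. So Theorem \ref{main} gives stability of the second kind for the configurations satisfying \eqref{H}, and for separated nuclei Theorem \ref{thermo} holds for the physical total energy as well.
\end{remark}

\begin{remark}
We have not computed $\eps$, and we do not claim that $\alpha=1/137$ is covered. The point is that $\eps$ does not depend on the number of nuclei. Nor do we identify $e_\infty$ with the periodic energy of \cite{CMPS}: the exchange term is concave, and ground states might break the lattice symmetry.
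\end{remark}

The idea that we take from \cite{S} is to approach the admissible states through the map $T(\gamma)=P^+_\gamma\gamma P^+_\gamma$, where $P_\gamma^+$ is the positive spectral projector of the mean field. After one step, the failure of admissibility is bounded by a small multiple of the displacement. In \cite{S} the displacement is measured in $X$, and the small factor is proportional to $\alpha$ times the number of electrons. Three changes make this factor independent of the size. First, we measure displacements by their direct and exchange energies. Second, we replace Poisson's equation by an obstacle problem, so that the mean field always has a spectral gap. Third, we follow each projection by a convex minimization, after which the Pauli principle bounds the local density. A screening estimate then shows that a minimizer never touches the obstacle. The outcome is formula \eqref{exact}, which expresses $E(\n)$ as a minimum over a \emph{convex} set. It allows us to cut and glue ground states without controlling their multipole moments.

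Some other ingredients have precedents. Estimates of spectral projectors in Coulomb and Hilbert-Schmidt norms go back to \cite{HLS}; see also \cite{FLT}. Meng \cite{M1} showed that S\'er\'e's procedure changes the energy only to second order. Minimization with a fixed projector is studied in \cite{BFHS}, and an iteration that refills the lowest levels is used in \cite{HS}. Linearizing the concave part of a functional is a standard device in optimization. Comparison arguments for screened potentials are familiar from \cite{LS,Sol}.\medskip

Section \ref{iteration} constructs the iteration. Theorem \ref{main} and Corollary \ref{infinite} are proved in Section \ref{existence}, Theorem \ref{thermo} in Section \ref{limit}, and Proposition \ref{collapse} in Section \ref{unbounded}.

\section{Projection and relaxation.}\label{iteration}

We assume \eqref{H} with $\eps\le L$. Unless otherwise stated, $C$ and $c$ denote positive universal constants. The small constant $L$ is fixed in this section. The number $\eps$ will be decreased finitely many times, depending only on $L$ and $\delta$. We write $\hs{\cdot}$ for the Hilbert-Schmidt norm. We fix a smooth radial probability density $\eta$, supported in $B(0,1)$ and bounded from below on $B(0,1/2)$.

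\subsection{Estimates on the spectral projectors.}

By \eqref{H} and the Cauchy-Schwarz inequality, $V^2\le\eps\alpha\,\n*(|x|^{-2}\1_{B(0,\ell)})$. Using Hardy's inequality in balls of radius $\ell$ and \eqref{H} again, we get
\begin{equation}\label{V}
\Vert VD^{-1}\Vert\le C\eps,\qquad 0\le\nu\le\eps\sqrt\alpha\,.
\end{equation}
Moreover $V\in L^2$ when $Z<\infty$. We define
\[
\kappa(\gamma):=\sup_{a\in\R^3}\int_{B(a,1)}\frac{\rho_\gamma(x)}{|x-a|}\,dx\,,\qquad
\mathcal G:=\{\gamma\in\Gamma:\ \alpha\kappa(\gamma)\le9L\}.
\]
The set $\mathcal G$ is convex. Since $\alpha(\rho_\gamma-\nu)*(e^{-|x|}/|x|)=\Phi_\gamma-(1-\Delta)^{-1}\Phi_\gamma$, we have, for small $\eps$,
\begin{equation}\label{inG}
\gamma\in\Gamma,\quad\Vert\Phi_\gamma\Vert_{L^\infty}\le L\quad\Longrightarrow\quad\gamma\in\mathcal G.
\end{equation}

For $0\le\gamma\le1$ we shall often use the inequalities
\begin{equation}\label{kernel}
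|\gamma(x,y)|^2\le\rho_\gamma(x)\rho_\gamma(y),\qquad\int|\gamma(x,y)|^2dy\le\rho_\gamma(x).
\end{equation}
Kato's inequality $|x-y|^{-1}\le\frac\pi2|D|$, applied for each fixed $y$, gives for any kernel $B$
\begin{equation}\label{column}
\hs{|D|^{-1/2}B}^2\le\frac\pi2\iint|x-y|\,|B(x,y)|^2,\quad\text{so that}\quad\hs{|D|^{-1/2}K_h}^2\le\frac\pi2\Ex(h).
\end{equation}
We denote by $\dot H^1$ the space of real functions in $L^6(\R^3)$ with gradient in $L^2$.

\begin{lemma}\label{exchange}
Let $Y\in X$, $0\le Y\le1$ and $\kappa=\kappa(Y)$. Then $0\le K_Y\le1+C\kappa$, and for $f\in\dot H^1\cap L^\infty$,
\[
\hs{|D|^{-1/2}[K_Y,f]}\le C(1+\kappa)\Vert\nabla f\Vert_{L^2}.
\]
\end{lemma}

\begin{proof}
Put $\rho=\rho_Y$ and $G(x)=e^{-|x|}/|x|$, so that $G*\rho\le C\kappa$. The operator $K_Y$ is nonnegative because $|x|^{-1}$ has a positive Fourier transform. By \eqref{kernel}, the operator with kernel $G(x-y)Y(x,y)$ has norm at most $\Vert G*\rho\Vert_{L^\infty}$. The function $|x|^{-1}-G(x)$ is the Fourier transform of a probability measure, so the rest of $K_Y$ is an average of the operators $e^{ik\cdot x}Ye^{-ik\cdot x}\le1$.

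For the commutator, write $f=f_1+f_2$ with $f_1=f*\eta$. Then $\Vert f_2\Vert_{H^1}\le C\Vert\nabla f\Vert_{L^2}$. We use the pointwise inequality $|f(x)-f(y)|\le|x-y|(m(x)+m(y))$ a.e., where $m$ is a constant times the maximal function of $|\nabla f|$ (see \cite{Haj}). The same inequality holds for $f_1$ with $m*\eta$. Hence
\[
\hs{[K_Y,f_1]}^2\le4\int\rho\,(m*\eta)^2\le4\int(\rho*\eta)\,m^2\le C\kappa\Vert\nabla f\Vert_{L^2}^2.
\]
By \eqref{column} and \eqref{kernel},
\[
\hs{|D|^{-1/2}[K_Y,f_2]}^2\le C\iint\frac{|Y(x,y)|^2f_2(x)^2}{|x-y|}\le C(1+\kappa)\int\rho f_2^2.
\]
Finally $\int\rho f_2^2\le C\kappa\Vert f_2\Vert_{H^1}^2$, by Schur's test for $\rho^{1/2}(1-\Delta)^{-1}\rho^{1/2}$.
\end{proof}

Our electrostatic potentials will belong to the closed convex set
\[
\mathcal C:=\{U\in\dot H^1:\ |U|\le L\},\qquad\text{with the norm}\quad\Vert U\Vert_*^2:=\frac1{4\pi\alpha}\int|\nabla U|^2.
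\]
For $(U,Y)\in\mathcal C\times\mathcal G$ we put
\[
H_{U,Y}:=D-V+U-\alpha K_Y,\qquad P^\pm_{U,Y}:=\1_{\R_\pm}(H_{U,Y}).
\]
We drop the indices when no confusion is possible. By \eqref{V} and Lemma \ref{exchange}, $\Vert(H-D)D^{-1}\Vert\le CL\le\frac14$ for $L$ small. So $H$ is self-adjoint on $H^1$, and
\begin{equation}\label{equiv}
\tfrac34\Vert D\psi\Vert\le\Vert H\psi\Vert\le\tfrac54\Vert D\psi\Vert,\qquad\tfrac34|D|\le|H|\le\tfrac54|D|.
\end{equation}
The operator $D^{-1}(H-D)D^{-1}$ is compact, hence so is $H^{-1}-D^{-1}$, and the spectrum of $H$ in $(-1,1)$ is discrete. With $R=R(z):=(H+iz)^{-1}$ we have
\begin{equation}\label{resolvent}
P^+=\frac12+\frac1{2\pi}\,{\rm p.v.}\!\int_\R R\,dz,\qquad\int_\R R^2dz=0,\qquad\int_\R|H|R^*R\,dz=\pi.
\end{equation}
By duality, the last identity implies
\begin{equation}\label{square}
\Big\Vert\int_\R|H|^{1/2}R(z)B(z)\,dz\Big\Vert_{\sigma_2}^2\le\pi\int_\R\hs{B(z)}^2\,dz.
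\end{equation}

We first show that $P^+$ and $R$ are almost local. Let $\zeta_a(x):=e^{-|x-a|/4}$.

\begin{lemma}\label{local}
Let $B$ be Hilbert-Schmidt with $\Vert B\Vert\le1$. Let $\zeta=\zeta_a$ and $M=1+\hs{\zeta B}$. Then
\[
\hs{[H,\zeta]B}\le M,\qquad\hs{\zeta P^+B}\le CM,\qquad\int_\R\hs{|H|^{1/2}\zeta RB}^2\,dz\le CM^2.
\]
\end{lemma}

\begin{proof}
We have $|\zeta(x)-\zeta(y)|\le\frac14|x-y|\max(\zeta(x),\zeta(y))$. So \eqref{kernel} gives $\alpha^2\hs{[K_Y,\zeta]}^2\le C\alpha^2\kappa(Y)\le1$. For any Hilbert-Schmidt $B'$ it follows that
\[
\hs{[H,\zeta]B'}\le\tfrac14\hs{\zeta B'}+\Vert B'\Vert.
\]
This contains the first estimate. Now use it with $B'=RB$ in the identity
\begin{equation}\label{comm}
\zeta RB=R\zeta B+R[H,\zeta]RB.
\end{equation}
Since $\Vert R\Vert\le\frac43$, the term $\hs{\zeta RB}$ can be absorbed on the left, and we find
\[
\hs{\zeta RB}+\hs{[H,\zeta]RB}\le CM(1+|z|)^{-1}.
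\]
The other two estimates follow from this bound, \eqref{comm} and \eqref{resolvent}.
\end{proof}

The next proposition replaces the Lipschitz estimate on the projector used in \cite{S}. Its constants do not involve $Z$.

\begin{prop}\label{proj}
Let $\gamma\in\mathcal G$, $f\in\dot H^1\cap L^\infty$ and $(U,Y),(U',Y')\in\mathcal C\times\mathcal G$. Then
\begin{align}
\hs{|D|^{-1/2}[P^+_{U,Y},f]\gamma^{1/2}}^2&\le CL\,\Vert f\Vert_*^2,\label{proj1}\\
\hs{|D|^{1/2}(P^+_{U',Y'}-P^+_{U,Y})\gamma^{1/2}}^2&\le CL\,\big(\Vert U'-U\Vert_*^2+\alpha\Ex(Y'-Y)\big).\label{proj2}
\end{align}
\end{prop}

\begin{proof}
Assume first that $\nabla f$ is bounded. We claim that
\begin{equation}\label{claim}
\int_\R\hs{D^{-1}[H,f]R\gamma^{1/2}}^2\,dz\le CL\Vert f\Vert_*^2.
\end{equation}
We have $[H,f]=-i\alp\cdot\nabla f-\alpha[K_Y,f]$. By Lemma \ref{exchange}, the second term contributes at most $C\Vert\nabla f\Vert^2_{L^2}=C\alpha\Vert f\Vert_*^2$. For the first one, the explicit kernel of $D^{-2}$ and Kato's inequality give
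\[
\Vert D^{-1}(\alp\cdot\nabla f)\psi\Vert^2\le\iint\frac{e^{-|a-y|}}{4\pi|a-y|}|\nabla f(a)|^2|\psi(y)|^2\,da\,dy\le C\int|\nabla f(a)|^2\,\Vert|H|^{1/2}\zeta_a\psi\Vert^2da.
\]
By Lemma \ref{local} with $B=\gamma^{1/2}$, this term contributes at most $C(1+\kappa(\gamma))\Vert\nabla f\Vert_{L^2}^2\le CL\Vert f\Vert_*^2$. This proves \eqref{claim}.

From \eqref{resolvent} we get
\[
[P^+,f]=-\frac1{2\pi}\int_\R R[H,f]R\,dz,\qquad\int_\R RfR\,dz=\int_\R R^2[H,f]R\,dz.
\]
The operators $|H|^{-1}D$ and $RD$ are uniformly bounded. So \eqref{square}, \eqref{claim} and \eqref{equiv} imply \eqref{proj1} and
\begin{equation}\label{RfR}
\Big\Vert|D|^{1/2}\int_\R RfR\,dz\ \gamma^{1/2}\Big\Vert^2_{\sigma_2}\le CL\Vert f\Vert_*^2.
\end{equation}
Both estimates extend to $f\in\dot H^1\cap L^\infty$ by mollification and lower semicontinuity. For $h\in X$, \eqref{square} and \eqref{column} give
\begin{equation}\label{RKR}
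\Big\Vert|D|^{1/2}\int_\R RK_hR\,dz\Big\Vert^2_{\sigma_2}\le C\int_\R\hs{K_hR}^2dz=C\pi\hs{K_h|H|^{-1/2}}^2\le C\Ex(h).
\end{equation}
Along the segment from $(U,Y)$ to $(U',Y')$, the derivative of $P^+$ is $-\frac1{2\pi}\int R(U'-U-\alpha K_{Y'-Y})R\,dz$. So \eqref{proj2} follows from \eqref{RfR}, \eqref{RKR} and $\alpha\le L$.
\end{proof}

\subsection{A truncated energy.}

For $\gamma\in\Gamma$ one has $\rho_\gamma-\nu\in L^{6/5}$, hence $\Phi_\gamma\in\dot H^1$. We put
\[
J(U,\gamma):=\int U(\rho_\gamma-\nu)-\frac12\Vert U\Vert_*^2=\frac12\Vert\Phi_\gamma\Vert_*^2-\frac12\Vert U-\Phi_\gamma\Vert_*^2.
\]
The maximizer $U_\gamma$ of $J(\cdot,\gamma)$ on $\mathcal C$ is the projection of $\Phi_\gamma$ onto $\mathcal C$. It satisfies
\begin{equation}\label{concave}
J(U_\gamma,\gamma)\ge J(U,\gamma)+\tfrac12\Vert U-U_\gamma\Vert_*^2\qquad\forall U\in\mathcal C.
\end{equation}
We define
\[
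\widehat\E(\gamma):=\tr\big((D-1-V)\gamma\big)+J(U_\gamma,\gamma)-\frac\alpha2\Ex(\gamma),
\]
and for $\gamma\in\mathcal G$ we write $H_\gamma:=H_{U_\gamma,\gamma}$ and $P^\pm_\gamma:=\1_{\R_\pm}(H_\gamma)$. If $|\Phi_\gamma|\le L$, then $U_\gamma=\Phi_\gamma$, $\widehat\E(\gamma)=\E(\gamma)$ and $H_\gamma=D_\gamma$.

We need the Lewy-Stampacchia inequalities, whose proof is short for constant obstacles.

\begin{lemma}
For $\gamma\in\Gamma$, the function $U=U_\gamma$ satisfies, in the sense of distributions,
\begin{equation}\label{LS}
4\pi\alpha(\rho_\gamma-\nu)\1_{\{U<L\}}\le-\Delta U\le4\pi\alpha(\rho_\gamma-\nu)\1_{\{U>-L\}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $0\le\varphi\in C_c^\infty$ and $\theta_t=\min(1,(U+L)/t)$ with $t>0$. For small $s>0$ we have $U-s\varphi\theta_t\in\mathcal C$, so
\[
\int\nabla U\cdot\nabla(\varphi\theta_t)\le4\pi\alpha\int(\rho_\gamma-\nu)\varphi\theta_t.
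\]
We drop the nonnegative term $\varphi\nabla U\cdot\nabla\theta_t$ and let $t\to0$. Since $\nabla U=0$ a.e. on $\{U=-L\}$, this gives the upper bound. The lower bound is symmetric.
\end{proof}

Given $\gamma\in\mathcal G$, we linearize the exchange term at $\gamma$ by setting
\[
F_\gamma(g):=\widehat\E(g)+\frac\alpha2\Ex(g-\gamma),\qquad g\in\Gamma.
\]
For $g,g'\in\Gamma$ and $f=U_{g'}-U_g$ we have
\begin{equation}\label{twosided}
\tfrac12\Vert f\Vert_*^2\le F_\gamma(g')-F_\gamma(g)-\tr\big((H_{U_g,\gamma}-1)(g'-g)\big)\le\int f(\rho_{g'}-\rho_g)-\tfrac12\Vert f\Vert_*^2.
\end{equation}
Indeed, the middle term equals $J(U_{g'},g')-J(U_g,g')$. It also equals $J(U_{g'},g)-J(U_g,g)+\int f(\rho_{g'}-\rho_g)$, and \eqref{concave} applies to both expressions.

\subsection{The iteration.}

For $\gamma\in\mathcal G$ we consider S\'er\'e's map, and a quantity that measures the failure of admissibility:
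\[
T\gamma:=P^+_\gamma\gamma P^+_\gamma\in\Gamma,\qquad\mathcal N(\gamma):=\hs{|H_\gamma|^{1/2}P^-_\gamma\gamma^{1/2}}^2.
\]

\begin{lemma}\label{Tstep}
For $\gamma\in\mathcal G$,
\[
\Vert U_{T\gamma}-U_\gamma\Vert_*^2\le CL\,\mathcal N(\gamma),\qquad F_\gamma(T\gamma)\le\widehat\E(\gamma)+\big(\tfrac73+CL\big)\mathcal N(\gamma).
\]
\end{lemma}

\begin{proof}
Write $P^\pm=P^\pm_\gamma$, $\mathcal N=\mathcal N(\gamma)$ and $f=U_{T\gamma}-U_\gamma$. Since $|H_\gamma|\ge\frac34$,
\[
\tr\big((H_\gamma-1)(T\gamma-\gamma)\big)=\tr\big((|H_\gamma|+1)P^-\gamma P^-\big)\le\tfrac73\mathcal N.
\]
We have $|f|\le2L$ and $P^-fP^+=-P^-[P^+,f]$. So, by \eqref{proj1},
\begin{align*}
\int f(\rho_{T\gamma}-\rho_\gamma)&=-\tr(fP^-\gamma P^-)-2\,{\rm Re}\tr(P^-fP^+\gamma P^-)\\
&\le CL\mathcal N+C\sqrt{L\mathcal N}\,\Vert f\Vert_*\le CL\mathcal N+\tfrac12\Vert f\Vert_*^2.
\end{align*}
Both statements now follow from \eqref{twosided} with $g=\gamma$ and $g'=T\gamma$.
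\end{proof}

We do not know that $\mathcal G$ is invariant under $T$. This is why we let the state relax inside the range of $P^+_\gamma$.

\begin{lemma}\label{Sstep}
For $\gamma\in\mathcal G$, the functional $F_\gamma$ has a minimizer $g$ on $\{g\in\Gamma:P^+_\gamma g=g\}$. It is a Fermi state of
\[
\widetilde H:=H_\gamma+P^+_\gamma(U_g-U_\gamma)P^+_\gamma
\]
at a level $\mu\in[\frac12,1]$, and $\tr g=Z$ if $\mu<1$. Moreover $\hs{Dg^{1/2}}^2\le CZ$ and, for a universal constant $C_0$,
\begin{equation}\label{tame}
\sup_a\hs{D\zeta_ag^{1/2}}\le C_0.
\end{equation}
\end{lemma}

\begin{proof}
Write $H=H_\gamma$ and $P^+=P^+_\gamma$. The functional $F_\gamma$ is the supremum over $U\in\mathcal C$ of the functionals $\tr((H-1+U-U_\gamma)g)+c_U$, where $c_U$ does not depend on $g$. Taking $U=U_\gamma$ shows that minimizing sequences are bounded in $X$. The negative part of $(H-1)P^+$ is compact, and so is $|D|^{-1/2}(U-U_\gamma)|D|^{-1/2}$. Hence each of these functionals is lower semicontinuous along weak-$*$ convergent sequences in the constraint set, and a minimizer $g$ exists.

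The right-hand side of \eqref{twosided} is at most $\frac12\Vert\Phi_{g'}-\Phi_g\Vert_*^2$, which is quadratic in $g'-g$. So $g$ also minimizes $g'\mapsto\tr((\widetilde H-1)g')$ on the same set. The operator $\widetilde H$ commutes with $P^+$, is negative on its kernel and at least $\frac12$ on its range, and has discrete spectrum in $(-1,1)$. The bathtub principle gives the Fermi property.

Let $B=g^{1/2}$ and $f=U_g-U_\gamma$. Then $HB=BA-P^+fB$, where $A=\widetilde H\1_{(0,1]}(\widetilde H)$ has norm at most one. This gives $\hs{DB}\le C\hs{B}$. With Lemma \ref{local} it also gives
\[
\hs{D\zeta_aB}\le\tfrac43\big(\hs{\zeta_aHB}+\hs{[H,\zeta_a]B}\big)\le C(1+\hs{\zeta_aB}).
\]
On the other hand, since $\Vert B\Vert\le1$, for every $\Lambda\ge1$ we have
\[
\hs{\zeta_aB}\le\hs{\1_{\{|D|\le\Lambda\}}\zeta_a}+\Lambda^{-1}\hs{D\zeta_aB}\le C\Lambda^{3/2}+\Lambda^{-1}\hs{D\zeta_aB}.
\]
A large universal $\Lambda$ yields \eqref{tame}.
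\end{proof}

We call an operator $0\le g\le1$ \emph{tame} if it satisfies \eqref{tame}. By Hardy's inequality, a tame operator satisfies
\begin{equation}\label{tame2}
\sup_a\int_{B(a,1)}\frac{\rho_g(x)}{|x-a|^2}\,dx\le C.
\end{equation}
So tame elements of $\Gamma$ belong to $\mathcal G$ when $\eps$ is small. Choosing for each $\gamma$ one minimizer $S\gamma:=g$ in Lemma \ref{Sstep}, we obtain a map $S:\mathcal G\to\mathcal G$. We put
\[
{\rm d}(\gamma,\gamma')^2:=\Vert U_\gamma-U_{\gamma'}\Vert_*^2+\alpha\Ex(\gamma-\gamma'),\qquad\mathcal L(\gamma):=\widehat\E(\gamma)+3\mathcal N(\gamma).
\]
The main result of this section is the following.

\begin{thm}\label{descent}
If $L$ is a small enough universal constant, then $\mathcal L$ is bounded from below on $\mathcal G$, and for all $\gamma\in\mathcal G$,
\[
\mathcal N(S\gamma)\le\tfrac1{24}\,{\rm d}(S\gamma,\gamma)^2,\qquad\mathcal L(S\gamma)+\tfrac18\,{\rm d}(S\gamma,\gamma)^2\le\mathcal L(\gamma).
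\]
\end{thm}

\begin{proof}
Let $g=S\gamma$. Since $P_g^-g^{1/2}=(P^+_\gamma-P^+_g)g^{1/2}$, the first inequality follows from \eqref{proj2}. The state $T\gamma$ is a competitor in Lemma \ref{Sstep}, so \eqref{twosided} gives
\[
F_\gamma(T\gamma)\ge F_\gamma(g)+\tfrac12\Vert U_{T\gamma}-U_g\Vert_*^2\ge\widehat\E(g)+\tfrac14{\rm d}(g,\gamma)^2-\tfrac12\Vert U_{T\gamma}-U_\gamma\Vert_*^2.
\]
By Lemma \ref{Tstep}, $\widehat\E(g)+\frac14{\rm d}(g,\gamma)^2\le\mathcal L(\gamma)$ for small $L$. Adding three times the first inequality gives the second one. Finally $\widehat\E(g)\ge-CZ$, because $\hs{Dg^{1/2}}^2\le CZ$, $J(U_g,g)\ge0$ and $\Ex(g)\le(1+\kappa(g))Z$.
\end{proof}

The constant $L$ is now fixed.

\section{Existence of ground states.}\label{existence}

We fix $\delta\in(0,L/10]$. Suppose that $\gamma$ is tame and that $U\in\mathcal C$ satisfies \eqref{LS}. Then $|\Delta U|\le4\pi\alpha(\rho_\gamma+\nu)$. Write $U=(\alpha-\Delta)^{-1}(\alpha U-\Delta U)$. The gradient of the kernel of $(\alpha-\Delta)^{-1}$ is bounded by $C|x|^{-2}e^{-\sqrt\alpha|x|/2}$, so \eqref{tame2} gives
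\begin{equation}\label{lip}
\Vert\nabla U\Vert_{L^\infty}\le C\sqrt\alpha.
\end{equation}
As $U\in L^6$, it follows that $U$ tends to zero at infinity.

Our first result is a screening estimate.

\begin{prop}\label{screen}
Let $0\le Z<\infty$. Let $\gamma$ be tame and trace-class, and let $U\in\mathcal C$ satisfy \eqref{LS}. Assume that $\gamma$ is a Fermi state of $H=D-V+U-\alpha K_\gamma$ at a level $\mu\in[\frac12,1]$. If $\eps$ is small enough, depending only on $\delta$, then
\[
\mu-1-2\delta\le U\le4\delta.
\]
If in addition $\tr\gamma=Z>0$, then $\mu>1-3\delta$.
\end{prop}

\begin{proof}
Put $\rho=\rho_\gamma$ and write $\gamma=\sum_jn_j|\psi_j\rangle\langle\psi_j|$, with $H\psi_j=\lambda_j\psi_j$ and $0<\lambda_j\le\mu$. By \eqref{V}, \eqref{tame2} and Lemma \ref{exchange}, $\Vert(V+\alpha K_\gamma)D^{-1}\Vert\le C\eps$.\medskip

\emph{Step 1: decay in the forbidden region.} Let
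\[
\Sigma:=\{U\le\mu-1+\delta\},\qquad s(x):=\dist(x,\Sigma),\qquad U':=\max(U,\mu-1+\delta).
\]
The operator $D+U'$ has no spectrum in $(-1+L,\mu+\delta)$. So for small $\eps$ the operator $H':=H+U'-U$ satisfies $\Vert(H'-\lambda)\psi\Vert\ge\frac\delta2\Vert\psi\Vert$ for all $\lambda\in[0,\mu]$.

Let $B(a,2r)$ be disjoint from $\Sigma$. Take a cut-off $\chi$ supported in this ball, equal to $1$ on $B(a,r)$, with $|\nabla\chi|\le C/r$. Then $(H'-\lambda_j)\chi\psi_j=[H,\chi]\psi_j$. By \eqref{kernel}, $\hs{[K_\gamma,\chi]}^2\le Cr^{-2}\int_{B(a,2r)}\rho$. Summing over $j$, we get
\[
\int_{B(a,r)}\rho\le\frac{C}{\delta^2r^2}\int_{B(a,2r)}\rho.
\]
If $\Sigma$ is empty, letting $r\to\infty$ gives $\gamma=0$. Otherwise we apply this inequality four times and use \eqref{tame2}:
\begin{equation}\label{decay}
\int_{B(a,1)}\rho\le C_\delta\,s(a)^{-5}\qquad\text{whenever }s(a)\ge16.
\end{equation}

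\emph{Step 2: the upper bound.} By \eqref{LS}, $-\Delta U\le4\pi\alpha\rho$. If $\Sigma$ is empty, $U$ is therefore subharmonic, so $U\le0$. Otherwise put $\overline U=U*\eta$ and
\[
w:=\overline U+\delta(s^{-1}+s^{-2})\qquad\text{on }\{s\ge16\}.
\]
Suppose that $w$ has a local maximum at a point $a$ with $s(a)>16$, and let $y\in\Sigma$ be closest to $a$. The smooth function $\overline U(x)+\delta(|x-y|^{-1}+|x-y|^{-2})$ lies below $w$ and equals it at $a$, so it also has a local maximum there. But by \eqref{decay} its Laplacian at $a$ is at least $2\delta s(a)^{-4}-C_\delta\alpha s(a)^{-5}$, which is positive for small $\eps$. So there is no such maximum.

By \eqref{lip}, $\overline U\le\mu-1+2\delta$ on $\{s\le16\}$, and hence $w\le\mu-1+3\delta$ on $\{s=16\}$. At infinity, $\limsup w\le\delta$. Thus $\overline U\le3\delta$ everywhere, and $U\le4\delta$ by \eqref{lip}.

In both cases $U<L$, so \eqref{LS} and the maximum principle give
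\begin{equation}\label{super}
-\Delta U\ge4\pi\alpha(\rho-\nu),\qquad U\ge\Phi_\gamma.
\end{equation}

\emph{Step 3: the Fermi level.} Suppose that $\tr\gamma=Z>0$ and $\mu\le1-3\delta$. Then $\Sigma$ is nonempty and bounded, $w\le0$ on $\{s=16\}$, and $w\to0$ at infinity. By Step 2, $w\le0$. So $\overline U(x)\le-\delta/(2|x|)$ for large $|x|$. But $\overline U\ge\Phi_\gamma*\eta$, and by Newton's theorem the mean of $\Phi_\gamma*\eta$ over the sphere of radius $r$ is $(\alpha(\tr\gamma-Z)+o(1))/r=o(1/r)$. This is a contradiction.\medskip

\emph{Step 4: the lower bound.} Choose $r=C/\delta$ and a normalized spinor $\psi$ supported in $B(0,r)$, with $\beta\psi=\psi$ and $\Vert\nabla\psi\Vert\le\delta/4$. Let $\widetilde U$ be the convolution of $U$ with $(2r)^{-3}\eta(\cdot/2r)$. Suppose that $\inf\widetilde U<\mu-1-\delta$. This infimum is negative, so it is attained at some point $a$. Put $\lambda=1+\widetilde U(a)$ and $\psi_a=\psi(\cdot-a)$. By \eqref{lip},
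\[
\Vert(H-\lambda)\psi_a\Vert\le\delta/4+Cr\sqrt\alpha+C\eps\le\delta/2.
\]
Since $(\lambda-\delta,\lambda+\delta)\subset(0,\mu)$, the spectral theorem gives $\int_{B(a,r)}\rho\ge\langle\psi_a,\gamma\psi_a\rangle\ge\frac34$. Then \eqref{super} and \eqref{V} imply
\[
-\Delta\widetilde U(a)\ge4\pi\alpha\,(cr^{-3}-\eps\sqrt\alpha)>0,
\]
which is impossible at a minimum. So $\widetilde U\ge\mu-1-\delta$, and $U\ge\mu-1-2\delta$ by \eqref{lip}.
\end{proof}

The next lemma allows us to take local limits of approximate solutions.

\begin{lemma}\label{loclim}
Let $V_n$ be associated with measures satisfying \eqref{H}, with $V_n\to V_\infty$ in $L^2_{\rm loc}$. Let $U_n$ satisfy $|U_n|\le L$ and \eqref{lip}. Let $g_n$ be tame trace-class Fermi states, at levels $\mu_n\in[\frac12,1]$, of self-adjoint operators $\widetilde H_n$ with domain $H^1$ such that
\[
\big\Vert\big(\widetilde H_n-(D-V_n+U_n-\alpha K_{g_n})\big)D^{-1}\big\Vert\to0.
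\]
Then, along a subsequence, $\mu_n\to\mu$, $U_n\to U$ locally uniformly, and $\chi g_n\chi\to\chi g\chi$ in trace norm for all $\chi\in C_c^\infty$. The operator $g$ is tame, $K_g$ is bounded, and $g$ is a Fermi state of $H=D-V_\infty+U-\alpha K_g$ at level $\mu$.
\end{lemma}

\begin{proof}
We extract a subsequence along which $\mu_n$ and $U_n$ converge and $g_n\to g$ weakly. Then $g$ is tame by lower semicontinuity. The operators $D\chi g_n\chi D$ are bounded in trace norm, and $\1_{{\rm supp}\chi}D^{-1}$ is compact. This gives the local convergence in trace norm. In particular the densities converge in $L^1_{\rm loc}$ and the kernels in $L^2_{\rm loc}$.

Let $\psi\in C_c^\infty$. By the Cauchy-Schwarz inequality, $K_{g_n}\psi\to K_g\psi$ in $L^2_{\rm loc}$. By \eqref{kernel} and \eqref{tame2}, $\Vert\1_{\{|x|>r\}}K_{g_n}\psi\Vert\le C_\psi/r$ for large $r$. The $K_{g_n}$ are uniformly bounded by Lemma \ref{exchange}, so $K_{g_n}\to K_g$ strongly. Hence $\widetilde H_n\to H$ on the core $C_c^\infty$, and thus in the strong resolvent sense. Passing to the limit, we get $g\varphi(H)=\varphi(H)$ for $\varphi\in C_c((0,\mu))$ and $g\varphi(H)=0$ for $\varphi\in C_c(\R\setminus[0,\mu])$. As $H$ is invertible, this is the Fermi property.
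\end{proof}

\begin{prop}\label{attained}
If $0<Z<\infty$, then $\mathcal L$ attains its infimum on $\mathcal G$.
\end{prop}

\begin{proof}
Let $(\gamma_n)$ be a minimizing sequence. Put $g_n=S\gamma_n$, $\rho_n=\rho_{g_n}$, and let $\widetilde H_n$ be given by Lemma \ref{Sstep}. By Theorem \ref{descent}, $(g_n)$ is also minimizing and ${\rm d}(g_n,\gamma_n)\to0$. Sobolev's inequality, \eqref{column} and \eqref{equiv} then give $\Vert(\widetilde H_n-H_{g_n})D^{-1}\Vert\to0$. Moreover, summing over the unit cubes $Q$ of a grid,
\begin{equation}\label{cubes}
\sum_Q\Vert\rho_n\Vert_{L^3(Q)}\le C\hs{Dg_n^{1/2}}^2\le CZ.
\end{equation}
In particular $U_{g_n}$ is bounded in $\dot H^1$. We apply Lemma \ref{loclim} and call the limit $g$.\medskip

We show that no cluster of electrons escapes to infinity. Let $|a_n|\to\infty$, translate everything by $-a_n$, and apply Lemma \ref{loclim} again. The translates of $V$ and $\nu$ tend to zero locally. The limit $(g',U')$ has $\tr g'\le Z$ and $U'\in\mathcal C$, and \eqref{LS} gives
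\[
4\pi\alpha\rho_{g'}\1_{\{U'<L\}}\le-\Delta U'\le4\pi\alpha\rho_{g'}.
\]
So $U'\ge0$, and Proposition \ref{screen} applies with $\n=0$. It gives $U'<L$, hence $U'=\alpha\rho_{g'}*|x|^{-1}$. By \eqref{kernel}, the operator $W=U'-\alpha K_{g'}$ then satisfies $0\le W\le L$. Suppose that $(D+W)\psi=\lambda\psi$ with $0<\lambda\le1$, and let $\psi_\pm=\1_{\R_\pm}(D)\psi$. Testing with $\psi_+-\psi_-$, as in \cite{S}, we find
\[
\langle\psi_+,(|D|-\lambda+W)\psi_+\rangle+\langle\psi_-,(|D|+\lambda-W)\psi_-\rangle=0,
\]
so $\psi=0$. Since $g'$ is a trace-class Fermi state of $D+W$, we conclude that $g'=0$.\medskip

It follows that $\sup_Q\Vert\rho_n-\rho_g\Vert_{L^1(Q)}\to0$. By interpolation with \eqref{cubes}, the norms $\Vert\rho_n-\rho_g\Vert_{L^{6/5}(Q)}$ tend to zero uniformly in $Q$, while their sum stays bounded. Hence $\rho_n\to\rho_g$ in $L^{6/5}(\R^3)$; this is the vanishing argument of \cite{Lions}. Consequently $U_{g_n}\to U_g$ in $\dot H^1$. Also $\Ex(g_n-g)\to0$, by \eqref{kernel} and generalized dominated convergence. So $\widetilde H_n\to H_g$ in the norm resolvent sense, and $g\in\mathcal G$ is a Fermi state of $H_g$. In particular $\mathcal N(g)=0$. Finally,
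\[
\widehat\E(g_n)=-\tr\big((1-|\widetilde H_n|)_+\,g_n\big)-\int U_{g_n}\nu-\frac12\Vert U_{g_n}\Vert_*^2+\frac\alpha2\Ex(g_n)+o(1).
\]
The operators $(1-|\widetilde H_n|)_+$ converge in norm to the compact operator $(1-|H_g|)_+$. Therefore $\mathcal L(g)=\widehat\E(g)=\lim\widehat\E(g_n)\le\inf_{\mathcal G}\mathcal L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma$ be any minimizer of $\mathcal L$ on $\mathcal G$. Theorem \ref{descent} gives ${\rm d}(S\gamma,\gamma)=0$, so $S\gamma=\gamma$. By Lemma \ref{Sstep}, $\gamma$ is a tame Fermi state of $H_\gamma$, and either $\mu=1$ or $\tr\gamma=Z$. In both cases Proposition \ref{screen} gives $\mu>1-3\delta$ and $|U_\gamma|\le5\delta<L$. Then $U_\gamma=\Phi_\gamma$ by \eqref{LS}. So $H_\gamma=D_\gamma$, and $\gamma$ is a competitor in Definition \ref{def}.

Conversely, every competitor in that definition belongs to $\mathcal G$ by \eqref{inG}, and $\mathcal L=\E$ on such states. We have proved that
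\begin{equation}\label{exact}
E(\n)=\min_{\gamma\in\mathcal G}\big(\widehat\E(\gamma)+3\mathcal N(\gamma)\big),
\end{equation}
and that the two problems have the same minimizers. In particular all ground states are tame.

Suppose that $\tr\gamma<Z$, so that $\mu=1$. Fix a constant spinor $\xi=\beta\xi$ and a finite-dimensional subspace of $C_c^\infty((1,2))$. For $u$ in this subspace, consider $\psi(x)=u(|x|/r)\xi$. We have $\langle\psi,(D-1)\psi\rangle=0$. For large $r$, Newton's theorem and Hardy's inequality give
\[
\langle\psi,(D_\gamma-1)\psi\rangle\le\langle\psi,\Phi_\gamma\psi\rangle\le-\frac{\alpha(Z-\tr\gamma)}{4r}\Vert\psi\Vert^2,\qquad\Vert(D_\gamma-1)\psi\Vert^2=O(r^{-2})\Vert\psi\Vert^2.
\]
So the quadratic form of $D_\gamma(D_\gamma-1)$ is negative on subspaces of arbitrary dimension. Then $\1_{(0,1)}(D_\gamma)$ has infinite rank, which is impossible since it lies below $\gamma$. Hence $\tr\gamma=Z$.

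Finally, $|D_\gamma|\ge1-5\delta-C\eps$, $\Ex(\gamma)\le CZ$, and
\[
\E(\gamma)=\tr\big((D_\gamma-1)\gamma\big)-\frac12\int\Phi_\gamma(\rho_\gamma+\nu)+\frac\alpha2\Ex(\gamma).
\]
This gives $|E(\n)|\le(10\delta+C\eps)Z\le11\delta Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{infinite}]
Apply Lemma \ref{loclim} to ground states for the measures $\n\1_{B(0,n)}$, and pass to the limit in Poisson's equation.
\end{proof}

\section{The thermodynamic limit.}\label{limit}

In this section the constants may depend on $\alpha$ and on the lattice, but not on the measures or the domains. All measures are finite and satisfy \eqref{H}. For $\n=0$ the ground state is $\gamma=0$, and $E(0)=0$.

Let $\gamma=\sum_jn_j|\psi_j\rangle\langle\psi_j|$ be a ground state for $\n$, with $D_\gamma\psi_j=\lambda_j\psi_j$. We define
\[
\tau:=\sum_jn_j\,{\rm Re}\,\psi_j^*(D-1-V)\psi_j,\qquad k(x):=\int\frac{|\gamma(x,y)|^2}{|x-y|}\,dy,
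\]
and the energy density
\[
e:=\tau+\tfrac12\Phi_\gamma(\rho_\gamma-\nu)-\tfrac\alpha2k,\qquad\text{so that}\quad E(\n)=\int e.
\]
The eigenvalue equations give $\tau=\sum_jn_j(\lambda_j-1)|\psi_j|^2-\Phi_\gamma\rho_\gamma+\alpha k$. With \eqref{kernel} and \eqref{tame2} we obtain the pointwise bounds
\begin{equation}\label{pointwise}
k+|\tau|\le C\rho_\gamma,\qquad|e|\le C(\rho_\gamma+\nu).
\end{equation}

For a domain $\Omega$, the \emph{layer} of $\Omega$ is the set of points within distance $\ell+1$ of $\partial\Omega$. It can be covered by $Cb(\Omega)$ unit balls, so its mass for $\rho_\gamma$, $\nu$ or $\n$ is $O(b(\Omega))$. We choose a smooth function $0\le\chi_\Omega\le1$, supported in $\{\dist(\cdot,\Omega^c)>\ell\}$ and equal to $1$ on $\{\dist(\cdot,\Omega^c)\ge\ell+1\}$, with first and second derivatives bounded by $C$. Since $\Phi_\gamma$ is bounded,
\[
\int\chi_\Omega(\rho_\gamma-\nu)=-\frac1{4\pi\alpha}\int\Phi_\gamma\Delta\chi_\Omega=O(b(\Omega)).
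\]
Thus ground states are locally neutral:
\begin{equation}\label{neutral}
\int_\Omega\rho_\gamma=\n(\Omega)+O(b(\Omega)).
\end{equation}
If $\n$ is carried by $\Omega$, then $\tr\gamma=\n(\Omega)$, so $\int_{\Omega^c}(\rho_\gamma+\nu)=O(b(\Omega))$. In that case \eqref{pointwise} gives
\begin{equation}\label{inside}
E(\n)=\int_\Omega e+O(b(\Omega)).
\end{equation}

We now use \eqref{exact} to glue ground states together.

\begin{lemma}\label{glue}
Let $\n$ be carried by a finite union of disjoint domains $\Omega_i$. For each $i$, let $e_i$ be the energy density of a ground state $\gamma_i$ for some measure that coincides with $\n$ on $\Omega_i$. Then
\[
E(\n)\le\sum_i\int_{\Omega_i}e_i+C\sum_ib(\Omega_i).
\]
\end{lemma}

\begin{proof}
We use the index $i$ for the quantities attached to $\gamma_i$, and we write $\chi_i=\chi_{\Omega_i}$ and $b=\sum_ib(\Omega_i)$. On the support of $\chi_i$ we have $V=V_i$ and $\nu=\nu_i$. We put
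\[
\gamma:=t\sum_i\chi_i\gamma_i\chi_i,\qquad U:=\sum_i\chi_i\Phi_i\in\mathcal C,
\]
where $t$ is the largest number in $[0,1]$ such that $\tr\gamma\le Z$. A unit ball meets the support of at most one $\chi_i$, so $\gamma\in\mathcal G$. By \eqref{neutral},
\begin{equation}\label{t}
(1-t)\sum_i\int\chi_i^2\rho_i=O(b).
\end{equation}
By \eqref{kernel} and \eqref{tame2}, for $x\in\Omega_i$,
\begin{equation}\label{tail}
\int(1-\chi_i(y)^2)\,|\gamma_i(x,y)|^2\Big(\frac1{|x-y|}+\frac1{|x-y|^2}\Big)dy\le\frac{C\rho_i(x)}{1+\dist(x,\Omega_i^c)}.
\end{equation}
The integral of the right-hand side over $\Omega_i$ is $O(b(\Omega_i))$.\medskip

\emph{The energy.} From \eqref{pointwise}, \eqref{t} and \eqref{tail} we get
\begin{align*}
\tr\big((D-1-V)\gamma\big)&=t\sum_i\int\chi_i^2\tau_i=\sum_i\int_{\Omega_i}\tau_i+O(b),\\
\Ex(\gamma)&=\sum_i\int_{\Omega_i}k_i+O(b).
\end{align*}
Let $\omega:=\rho_\gamma-\nu+(4\pi\alpha)^{-1}\Delta U$. Apart from the term $(t-1)\sum_i\chi_i^2\rho_i$, this function is supported in the layers. So $\Vert\omega\Vert_{L^1}=O(b)$, by \eqref{t} and \eqref{lip}. Hence
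\[
J(U,\gamma)=\frac12\int U(\rho_\gamma-\nu+\omega)=\frac12\sum_i\int_{\Omega_i}\Phi_i(\rho_i-\nu_i)+O(b).
\]
Moreover,
\[
0\le J(U_\gamma,\gamma)-J(U,\gamma)=\int(U_\gamma-U)\,\omega-\frac12\Vert U_\gamma-U\Vert_*^2.
\]
Thanks to the obstacle, $|U_\gamma-U|\le2L$. So $J(U_\gamma,\gamma)-J(U,\gamma)$ and $\Vert U_\gamma-U\Vert_*^2$ are both $O(b)$. Altogether, $\widehat\E(\gamma)=\sum_i\int_{\Omega_i}e_i+O(b)$.\medskip

\emph{The failure of admissibility.} Let $H=H_{U,\gamma}$ and $P^-=P^-_{U,\gamma}$. If $\psi$ is one of the eigenfunctions that make up $\gamma_i$, with eigenvalue $\lambda>0$, then $(H-\lambda)\chi_i\psi=A_i\psi$, where
\[
A_i:=-i\alp\cdot\nabla\chi_i+\chi_i(\chi_i-1)\Phi_i+\alpha\chi_iK_{\gamma_i}(1-t\chi_i^2).
\]
By the spectral theorem, $\Vert|H|^{1/2}P^-\chi_i\psi\Vert\le C\Vert A_i\psi\Vert$. The first two terms of $A_i$ are bounded and supported in the layer of $\Omega_i$. The Hilbert-Schmidt norm of the third is estimated by \eqref{tail} and \eqref{t}. Therefore
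\[
\hs{|D|^{1/2}P^-\gamma^{1/2}}^2\le C\sum_i\hs{A_i\gamma_i^{1/2}}^2=O(b).
\]
Since $\Vert U_\gamma-U\Vert_*^2=O(b)$, estimate \eqref{proj2} gives $\mathcal N(\gamma)=O(b)$. The lemma follows from \eqref{exact}.
\end{proof}

\begin{corollary}\label{additive}
If $\n$ is carried by a finite union of disjoint domains $\Omega_i$, then
\[
\Big|E(\n)-\sum_iE(\n\1_{\Omega_i})\Big|\le C\sum_ib(\Omega_i).
\]
\end{corollary}

\begin{proof}
For the upper bound on $E(\n)$, apply Lemma \ref{glue} with ground states for the measures $\n\1_{\Omega_i}$, and use \eqref{inside}. For the lower bound, let $e$ be the energy density of a ground state for $\n$. Lemma \ref{glue}, applied to $\n\1_{\Omega_i}$ with the single domain $\Omega_i$, gives $E(\n\1_{\Omega_i})\le\int_{\Omega_i}e+Cb(\Omega_i)$. We sum over $i$, and use \eqref{inside} and $b(\bigcup_i\Omega_i)\le\sum_ib(\Omega_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thermo}]
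Fix $n\ge2$, and let $\bar e_n$ be the expectation of $E(\n\1_{Q_n})/|Q_n|$. Tile space by translates of $Q_n$. Divide $\Omega_j$ into the blocks that it contains and the remaining single cells. These cells are within distance $Cn$ of $\Omega_j^c$, so their number is at most $Cn\,b(\Omega_j)=o(|\Omega_j|)$. Each of them has energy $O(1)$.

The energies of the blocks are independent, identically distributed, and take finitely many values. For large $j$ there are at least $c_nj$ blocks, because the sequence of domains is strictly increasing. By Hoeffding's inequality and the Borel-Cantelli lemma, their average tends to $\bar e_n|Q_n|$ almost surely. Corollary \ref{additive} now gives
\[
\limsup_{j\to\infty}\Big|\frac{E(\n\1_{\Omega_j})}{|\Omega_j|}-\bar e_n\Big|\le C\,\frac{b(Q_n)}{|Q_n|}\le C\,\frac{\log n}n\qquad\text{almost surely.}
\]
This holds for every $n$. So $(\bar e_n)$ is a Cauchy sequence, its limit $e_\infty$ satisfies $|e_\infty-\bar e_n|\le Cn^{-1}\log n$, and $E(\n\1_{\Omega_j})/|\Omega_j|\to e_\infty$ almost surely.
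\end{proof}

\section{Collapse without the bound on the potential.}\label{unbounded}

It remains to prove Proposition \ref{collapse}. Constants are again universal. Let $t>0$ be a small universal number, and put
\[
N:=\lceil(t\alpha)^{-3/2}\rceil,\qquad\lambda:=\alpha N,\qquad\sigma:=t^{7/8}.
\]
We assume $Z\ge N$. Below, $o(1)$ refers to the limit $\alpha\to0$ with $t$ fixed. Note that $N^{1/3}\le t\lambda$ and $\alpha N^{2/3}\le2/t$.\medskip

\emph{An approximately admissible state.} Take real normalized functions $u_1,\dots,u_N\in C_c^\infty(B(0,1))$ with disjoint supports of diameter at most $CN^{-1/3}$. We can arrange that $\Vert\nabla u_j\Vert\le CN^{1/3}$, that $\rho_0:=\sum_ju_j^2\le CN$, and that $\rho_0/N$ tends weakly to the uniform probability measure on the ball. Let $\xi$ be a unit spinor with $\alpha_1\xi=-\xi$, where $\alpha_1$ is the first Dirac matrix. The functions $\phi_j:=e^{4i\lambda x_1/5}u_j\xi$ are orthonormal, and
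\[
\Vert(-i\alp\cdot\nabla+\tfrac45\lambda)\phi_j\Vert\le Ct\lambda.
\]

Let $\mathcal Z$ be the set of $\Psi=(\psi_j)\in(H^1)^N$ such that $\gamma_\Psi:=\sum_j|\psi_j\rangle\langle\psi_j|\le1$ and, with $v_j:=\psi_j-\phi_j$,
\[
\sum_j\big(\Vert v_j\Vert^2+\lambda^{-2}\Vert\nabla v_j\Vert^2\big)\le\sigma^2N.
\]
This set is convex, and it is compact and metrizable for the weak topology.

Let $\gamma_{\Psi,r}\in\Gamma$ be the state built from the functions $r^{-3/2}\psi_j((x-a)/r)$. Under this dilation, $rD_{\gamma_{\Psi,r}}$ is unitarily equivalent to
\[
H_\Psi:=-i\alp\cdot\nabla+A+\alpha\rho_{\gamma_\Psi}*|x|^{-1}-\alpha K_{\gamma_\Psi},\qquad A:=r\beta-r\alpha\,(\n*|x|^{-1})(a+r\,\cdot).
\]
For small $r$, \eqref{V} gives $\Vert A\psi\Vert\le\frac12\Vert\nabla\psi\Vert+\Vert\psi\Vert$. Given such an $r$, we take $|a|$ so large that $\Vert A\phi_j\Vert\le1$ for all $j$.\medskip

\emph{Estimates on the mean field.} For $\Psi\in\mathcal Z$ write $\rho_{\gamma_\Psi}=\rho_0+\rho_1+\rho_2$, with $\rho_2=\sum_j|v_j|^2$ and $|\rho_1|\le2\sqrt{\rho_0\rho_2}$. Put $W_m=\alpha\rho_m*|x|^{-1}$ for $m=0,1,2$. The function $W_0/\lambda$ is uniformly bounded and Lipschitz, and it equals $\frac12(3-|x|^2)+o(1)$ on the ball. The function $\rho_1$ is supported in the ball and $\Vert\rho_1\Vert_{L^2}\le C\sigma N$, so $\Vert W_1\Vert_{C^{1/2}}\le C\sigma\lambda$. Since $\sum_j|v_j\rangle\langle v_j|\le4$, the Lieb-Thirring inequality gives $\int\rho_2^{5/3}\le C\lambda^2\sigma^2N$. Hence
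\[
\Vert W_2\Vert_{L^\infty}\le C\alpha\Vert\rho_2\Vert_{L^1}^{1/6}\Vert\rho_2\Vert_{L^{5/3}}^{5/6}\le Ct^{1/6}\lambda,\qquad\Vert W_2\Vert_{L^2(B(0,1))}\le C\alpha\Vert\rho_2\Vert_{L^1}\le C\sigma^2\lambda.
\]
By \eqref{kernel}, $\alpha\Vert K_{\gamma_\Psi}\Vert\le C\lambda$ and
\[
\alpha^2\sum_j\Vert K_{\gamma_\Psi}\phi_j\Vert^2\le\alpha^2\iint\frac{\rho_{\gamma_\Psi}(x)\rho_0(y)}{|x-y|^2}\le C\lambda^2.
\]
Pick $x_j\in{\rm supp}\,u_j$ and set $\lambda_j=(W_0+W_1)(x_j)-\frac45\lambda$. For $t$ and $\alpha$ small we have $\lambda_j\in[\lambda/10,\lambda]$, and the above estimates give
\begin{equation}\label{quasi}
\sum_j\Vert(H_\Psi-\lambda_j)\phi_j\Vert^2\le C\lambda^2N\,\big(t^2+\sigma^4+N^{-1/3}\big).
\end{equation}

\emph{An exactly admissible state.} Let $\varphi\in C_c((0,\infty))$, with $0\le\varphi\le1$ and $\varphi=1$ on $[\lambda/20,2\lambda]$. Consider the map $\Psi\mapsto(\varphi(H_\Psi)\phi_j)_j$. By the spectral theorem, $v_j'=(\varphi(H_\Psi)-1)\phi_j$ satisfies
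\[
\lambda\Vert v_j'\Vert+\Vert\nabla v_j'\Vert\le C\big(\lambda\Vert v_j'\Vert+\Vert H_\Psi v_j'\Vert\big)\le C\Vert(H_\Psi-\lambda_j)\phi_j\Vert.
\]
By \eqref{quasi}, the map sends $\mathcal Z$ into itself if first $t$ and then $\alpha$ are small enough. It is weakly continuous. Indeed, weak convergence of $\Psi$ implies strong convergence of the direct and exchange operators, as in Lemma \ref{loclim}, and hence strong resolvent convergence of $H_\Psi$. The Schauder-Tychonoff theorem provides a fixed point $\Psi$, and then $\gamma_{\Psi,r}\in\Gamma^+$.

To bound its energy we drop the nuclear attraction and the exchange term, which are negative. The electrostatic energy of a unit charge spread uniformly over the unit ball is $\frac35$. We obtain
\[
\E(\gamma_{\Psi,r})\le\frac{\lambda N}r\Big(-\frac45+\frac35+Ct^{1/6}+o(1)\Big)+\frac\alpha2\iint\frac{\nu(x)\nu(y)}{|x-y|},
\]
where the $o(1)$ is uniform in $r$. For $t$ and $\alpha$ small the bracket is at most $-\frac1{10}$. Letting $r\to0$ proves Proposition \ref{collapse}.\qed

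\end{document}
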